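# A Fujita–Kato theorem and weak–strong uniqueness for 3D compressible Navier–Stokes flows with merely bounded density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the barotropic compressible Navier–Stokes equations in $\mathbb R^3$ with a nonlinear pressure law, a bounded initial density that may vanish, and an initial velocity in the critical space $H^{1/2}$. We prove local existence when $\Delta^{-1}\operatorname{div}(\rho_0u_0)$ is bounded, and show that this condition is necessary, in our solution class, for the density to stay bounded above and below. For small data the solution is global. It is unique among all finite-energy weak solutions with bounded density. In particular, Hoff's three-dimensional solutions with initial velocity in $H^s$, $s>1/2$, are unique for every pressure $A\rho^\gamma$, $\gamma\ge1$.

## 1. Introduction

Consider, for $x\in\mathbb R^3$,

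$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+Lu+\nabla P(\rho)=0. \tag{1.1}
$$

Here $L=-\mu\Delta-(\mu+\lambda)\nabla\operatorname{div}$, with $\mu>0$ and $\nu:=2\mu+\lambda>0$. We assume that $P\in C^1([0,\infty))\cap C^\infty((0,\infty))$ and that $sP''(s)$ is bounded near $0$. This includes $As^\gamma$ for every $\gamma\geq1$. Subtracting a constant, we normalize $P(1)=0$. The data always satisfy

$$
0\le\rho_0\in L^\infty,\qquad \rho_0-1\in L^2,\qquad u_0\in L^2. \tag{1.2}
$$

### 1.1. Previous results

**Existence.** The critical theory initiated by Danchin [5, 6] takes $u_0\in\dot B^{1/2}_{2,1}$ and $\rho_0-1\in\dot B^{3/2}_{2,1}$, or their $L^p$ analogues. It therefore requires a continuous density.

For merely bounded density, the constructions I know require a subcritical velocity. It is taken in a high Lebesgue space or in $H^s$, $s>1/2$, by Hoff [17, 18], in $H^1$ by Desjardins [11], and in slightly subcritical Besov spaces by Danchin, Fanelli and Paicu [8]. The estimates with vacuum of Huang, Li and Xin [20] also need $s>1/2$.

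Critical velocity and bounded density have been combined for the pressureless system [10, 26], and for the incompressible system [27, 7, 15], where they extend the theorem of Fujita and Kato.

**Uniqueness.** The weak–strong uniqueness theorems of Germain [14] and Feireisl, Jin and Novotný [13] require a derivative of the reference density. For discontinuous densities in three dimensions, uniqueness is known for linear pressure (Hoff [19], Danchin–Mucha [9]) or under striated regularity of the density [8, 21]. Danchin and Mucha conjectured that linearity of the pressure is unnecessary.

Pescatore and Violini [24] recently proved that conjecture on the two-dimensional torus, for $P\in C^1$. Their reference solution has $H^1$ initial velocity. Their competing solution must satisfy the energy equality and $\operatorname{div}u\in L^1_tL^\infty_x$. To my knowledge the three-dimensional problem has remained open, even for smooth $u_0$.

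### 1.2. New results

Write $\|\cdot\|_q$ for the $L^q(\mathbb R^3)$ norm, and set

$$
p=P(\rho),\qquad \dot f=D_tf=\partial_tf+u\cdot\nabla f,\qquad 
a(f,g)=\int\mu\nabla f:\nabla g+(\mu+\lambda)\operatorname{div}f\operatorname{div}g .
$$

Then $a(f,f)\simeq\|\nabla f\|_2^2$.

A **weak solution** on $[0,T]$ means a distributional solution of (1.1), with initial density $\rho_0$ and momentum $\rho_0u_0$, such that

$$
0\le\rho\in L^\infty_{t,x},\qquad \rho-1,\ \sqrt\rho\,u\in L^\infty_tL^2,\qquad u\in L^2_tH^1,
$$

and, for almost every $t$,

$$
\frac12\int\rho|u|^2(t)+\int_0^ta(u,u)\le\frac12\int\rho_0|u_0|^2+\int_0^t\!\!\int p\operatorname{div}u. \tag{1.3}
$$

For bounded densities, renormalization shows that (1.3) is the usual energy inequality.

A **Fujita–Kato solution** is a weak solution with $\dot u\in L^2(s,T;H^1)$ for all $s>0$ and $N_T(u)<\infty$, where

$$
\begin{aligned}
N_T(f)^2={}&\operatorname*{ess\,sup}_{0<t<T}\big(t^{1/2}\|\nabla f\|_2^2+t^{3/2}\|\sqrt\rho\dot f\|_2^2\big)\\
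&+\int_0^T\big(t^{-1/2}\|\nabla f\|_2^2+t^{1/2}\|\sqrt\rho\dot f\|_2^2+t^{3/2}\|\nabla\dot f\|_2^2\big)dt .
\end{aligned}
$$

This quantity is invariant under parabolic scaling.

**Theorem A (weak–strong uniqueness).** If the data (1.2) admit a Fujita–Kato solution on $[0,T]$, then every weak solution on $[0,T]$ with these data coincides with it.

**Theorem B (critical existence).** Assume (1.2) and $u_0\in H^{1/2}$. Put $\psi_0=\Delta^{-1}\operatorname{div}(\rho_0u_0)\in L^6$.

1. If $\psi_0\in L^\infty$, there is a Fujita–Kato solution on some interval $[0,T]$, $T>0$. If also $1/\rho_0\in L^\infty$, then $1/\rho\in L^\infty_{t,x}$.
2. Conversely, if a Fujita–Kato solution exists, then $\rho_0e^{\psi_0/\nu}\in L^\infty$. If moreover $1/\rho\in L^\infty_{t,x}$, then $\psi_0\in L^\infty$.

**Theorem C (global existence).** Assume also that $(s-1)P(s)>0$ for $0<s\ne1$. For every $M$ there is $\varepsilon>0$ such that, if

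$$
\|\rho_0\|_\infty+\|\psi_0\|_\infty\le M,\qquad \|\rho_0-1\|_2+\|u_0\|_{H^{1/2}}\le\varepsilon,
$$

then the solution is global, is a Fujita–Kato solution on every $[0,T]$, and has $\rho\in L^\infty(\mathbb R_+\times\mathbb R^3)$.

**Remarks.**

- Since $|x|^{-2}\in L^{3/2,\infty}$, the condition $\psi_0\in L^\infty$ holds for every bounded $\rho_0$ if $u_0$ lies in the Lorentz space $L^{3,1}$. This covers $B^{1/2}_{2,1}$ and $H^s$, $s>1/2$.
- Take $\rho_0=1$ and $u_0=\nabla\phi$, with $\phi\in H^{3/2}$ unbounded above. Then there is no Fujita–Kato solution, however small $\phi$ is.
- Hoff's estimates for $H^s$ data, $1/2<s\le1$, bound the supremum of $t^{1-s}\|\nabla u\|_2^2+t^{2-s}\|\sqrt\rho\dot u\|_2^2$ and the integral of $t^{1-s}\|\sqrt\rho\dot u\|_2^2+t^{2-s}\|\nabla\dot u\|_2^2$. They imply $N_T(u)<\infty$, so Theorem A applies.
- The competitor in Theorem A has bounded density, as in [14]. No claim is made about weak solutions with unbounded density.

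### 1.3. Method and credit

The starting point is the idea of Danchin, Mucha and Tolksdorf [10] for pressureless flow. Real interpolation of linear parabolic estimates, time weights and Hölder's inequality in time produce a scale-invariant $L^1_tL^\infty_x$ bound. This bound controls a merely bounded density, and the weighted estimates then give uniqueness along trajectories.

In [10] the bound is on $\nabla u$, which is not available here. Instead we interpolate to obtain $t^{-1/4}\nabla u\in L^2_tL^2$ and $t^{1/4}\nabla u\in L^2_tL^6$. These are weighted counterparts of the dual Lorentz spaces $L^{4,2}_t$ and $L^{4/3,2}_t$. Their product gives an $L^1_tL^\infty_x$ bound on the commutator in the Lions–Desjardins equation for $\log\rho$ [22, 11].

Interpolation of energy estimates with frozen coefficients appears in [18, 27, 7]. We also use Hoff's material-derivative estimates [17] and the effective velocity [16, 8].

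Theorem A shares its outline with [24]: a relative energy for effective velocities, and a splitting of the pressure difference into displacement and compression. There are three main differences.

- Compression is measured logarithmically, on generalized trajectories. This removes the hypothesis $\operatorname{div}u\in L^1_tL^\infty_x$.
- Displacement is measured in $L^2\cap L^3$ with weight $t^{-3/4}$, which exactly matches the critical bound on $\nabla\dot u$.
- The initial layer is treated at critical regularity, with vacuum allowed.

## 2. Preliminaries

Constants may depend on $\mu,\lambda,P$ and on bounds for $\sup\rho$ and $\sup_t\|\rho-1\|_2$. Repeated indices are summed. Set

$$
\mathcal B=(1-\Delta)^{-1},\qquad \mathcal R_{jk}=\Delta^{-1}\partial_j\partial_k,\qquad \Psi=\Delta^{-1}\operatorname{div}.
$$

### 2.1. Standard tools

Besides Sobolev and Calderón–Zygmund estimates, we use $\|f\|_\infty^2\lesssim\|\nabla f\|_2\|\nabla f\|_6$ and the commutator theorem of Calderón and Coifman–Meyer [2, 3]:

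$$
\|\nabla[b,\mathcal R_{jk}]g\|_{3/2}\lesssim\|\nabla b\|_2\|g\|_6. \tag{2.1}
$$

If $\mathsf M$ is the maximal operator and $f\in W^{1,1}_{\rm loc}$, then for $x,x'$ outside a null set (see [4]),

$$
|f(x)-f(x')|\lesssim|x-x'|\big(\mathsf M\nabla f(x)+\mathsf M\nabla f(x')\big). \tag{2.2}
$$

Morrey's inequality and the $L^6\to L^\infty$ heat estimate give

$$
\|(1-e^{t\Delta})\Psi g\|_\infty\lesssim t^{1/4}\|g\|_6,\qquad 
\|e^{t\Delta}\Psi g\|_\infty\lesssim t^{-1/4}\|g\|_2. \tag{2.3}
$$

Writing $f=\rho f+(1-\rho)f$ and using $1-\rho\in L^3$, we get

$$
\|f\|_{H^1}\lesssim\|\sqrt\rho f\|_2+\|\nabla f\|_2. \tag{2.4}
$$

We also use the DiPerna–Lions theory [12, 22]. If a bounded $\rho$ solves the continuity equation with $u\in L^2_tH^1$, its spatial mollifications satisfy $D_t\rho_\epsilon\to-\rho\operatorname{div}u$ in $L^1_tL^1_{\rm loc}$. Moreover $\rho\in C([0,T];L^1_{\rm loc})$, and for $\beta\in C^1$,

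$$
\partial_t\beta(\rho)+\operatorname{div}(\beta(\rho)u)=(\beta(\rho)-\rho\beta'(\rho))\operatorname{div}u. \tag{2.5}
$$

In particular a weak solution has $\rho-1\in C([0,T];L^2)$, and

$$
\|\rho(t)-1\|_2\le\|\rho_0-1\|_2+(1+\sup\rho)\int_0^t\|\nabla u\|_2. \tag{2.6}
$$

Its momentum $\rho u$ is weakly continuous in $L^2$.

### 2.2. Effective velocity and test fields

For a weak solution define

$$
v=-\nu^{-1}\nabla\mathcal Bp,\qquad w=u-v,\qquad F=\nu\operatorname{div}u-p .
$$

Then

$$
Lu+\nabla p=Lw-\nu v,\qquad F=\nu\operatorname{div}w-\mathcal Bp. \tag{2.7}
$$

Since $p$ is bounded in $L^2\cap L^\infty$, the field $v$ is bounded in $W^{1,q}$ for $2\le q<\infty$ and is uniformly log-Lipschitz. Put $h(s)=P(s)-sP'(s)$, which is Lipschitz on bounded intervals, and $\mathcal T_j=\partial_j\nabla\mathcal B$. By (2.5), $\partial_tv\in L^2_tL^2$ and

$$
-\nu\dot v=[u^j,\mathcal T_j]p+\nabla\mathcal B\big(h(\rho)\operatorname{div}u\big). \tag{2.8}
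$$

Call $U$ *admissible* on $[s,t]$ if $U\in H^1(s,t;L^2)\cap L^\infty(s,t;H^1\cap W^{1,6})$. By density we may test the momentum equation with $U$ and the continuity equation with $|U|^2/2$. This gives

$$
\Big[\int\rho\big(\tfrac12|U|^2-u\cdot U\big)\Big]_s^t
=\int_s^t\Big(\int\rho(U-u)\cdot D_tU+a(u,U)-\int p\operatorname{div}U\Big). \tag{2.9}
$$

For a Fujita–Kato solution, testing the continuity equation with $u\cdot\varphi$, $\varphi\in C_c^\infty$, shows that $\rho\dot u+Lu+\nabla p=0$ for $t>0$. Ellipticity gives

$$
\|\nabla u\|_6\lesssim\|\rho\dot u\|_2+\|p\|_6,\qquad 
\|\nabla^2w\|_q+\|\nabla F\|_q\lesssim\|\rho\dot u\|_q+\|p\|_q\quad(q=2,6). \tag{2.10}
$$

Hence $u$ is admissible on $[s,T]$ for $s>0$, and (2.9) gives the energy *equality* between positive times. This argument does not use (1.3).

Finally, put $\theta=\|\nabla u\|_2\|\nabla u\|_6$. For $T\le1$, (2.10) and Cauchy–Schwarz give

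$$
\|u\|_\infty^2+\|\nabla u\|_3^2\lesssim\theta,\qquad \int_0^T\theta\,dt\lesssim N_T(u)+N_T(u)^2. \tag{2.11}
$$

### 2.3. Trajectories

We need a version of the superposition principle [1] for infinite mass.

**Lemma 2.1.** For every weak solution there is a $\sigma$-finite measure $m$ on curves $X\in C([0,T];\mathbb R^3)$ such that $X(t)_\#m=\rho(t)\,dx$ for every $t$. Almost every curve is absolutely continuous and solves $X'=u(t,X)$. For each $t$, the quantity $\eta(t)=\rho(t,X(t))$ satisfies

$$
\eta(t)=\rho_0(X(0))\exp\Big(-\int_0^t\operatorname{div}u(s,X(s))\,ds\Big)>0\qquad m\text{-a.e.} \tag{2.12}
$$

*Proof.* Set $\rho^\epsilon=e^{\epsilon\Delta}\rho$ and $u^\epsilon=e^{\epsilon\Delta}(\rho u)/\rho^\epsilon$. The sets $\{\rho(t)<1/2\}$ have uniformly bounded measure, so $\inf\rho^\epsilon>0$. Thus $u^\epsilon$ is bounded and Lipschitz in $x$. Its flow carries $\rho^\epsilon(0)\,dx$ to a measure $m^\epsilon$ on curves, with marginals $\rho^\epsilon(t)\,dx$. By Jensen's inequality,

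$$
\iint|X'|^2\,dt\,dm^\epsilon=\iint\rho^\epsilon|u^\epsilon|^2\le\iint\rho|u|^2 .
$$

The finite measures $(1+|X(0)|)^{-4}m^\epsilon$ are therefore bounded and tight. Write a narrow limit as $(1+|X(0)|)^{-4}m$. Since $m^\epsilon\{\sup_t|X(t)-X(0)|>r\}\le Cr^{-2}$, no mass comes in from infinity, and the marginals of $m$ are $\rho(t)\,dx$.

For a continuous compactly supported field $b$, lower semicontinuity gives

$$
\iint|X'-b(t,X)|^2\,dt\,dm\le\liminf\iint\rho^\epsilon|u^\epsilon-b|^2\le\iint\rho|u-b|^2 .
$$

Letting $b\to u$ in $L^2_{t,x}$ proves $X'=u(t,X)$.

Apply the chain rule to $\rho_\epsilon(t,X(t))$, on curves that stay in a fixed ball. The marginals are bounded, so we may pass to the limit in $L^1(m)$. We obtain $\eta(t)=\eta(0)-\int_0^t\eta\operatorname{div}u(s,X(s))\,ds$. Solving this linear equation gives (2.12). ∎

## 3. Critical estimates

A *smooth solution* has $(\rho-1,u)\in C^\infty_tH^\infty$ and $\inf_x\rho>0$. For data in this class, the classical local theory [23, 6] gives a unique smooth solution. It continues as long as its Sobolev norms and $\|1/\rho\|_\infty$ stay bounded.

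### 3.1. The velocity

Fix a smooth solution. For $\kappa\in\{0,1\}$, let $f$ be an $H^\infty$ solution of the linear parabolic system

$$
\rho\dot f+Lf+\kappa\nabla p=0. \tag{3.1}
$$

Write $e_0=\|\sqrt\rho f\|_2^2$, $e_1=a(f,f)$, $e_2=\|\sqrt\rho\dot f\|_2^2$ and $e_3=a(\dot f,\dot f)$. Then

$$
\tfrac12e_0'+e_1=\kappa\int p\operatorname{div}f, \tag{3.2}
$$

$$
\Big(\tfrac12e_1-\kappa\int p\operatorname{div}f\Big)'+e_2\le C\int|\nabla u||\nabla f|(|\nabla f|+\kappa), \tag{3.3}
$$

$$
e_2'+e_3\le C\int|\nabla u|^2(|\nabla f|^2+\kappa). \tag{3.4}
$$

The first two follow by testing with $f$ and $\dot f$, using

$$
\partial_j\dot f=D_t\partial_jf+\partial_ju^k\partial_kf,\qquad |p|\le C,\qquad|\dot p|\le C|\nabla u|.
$$

For the third, write (3.1) as $\rho\dot f=\partial_jS_j$, where $S_j^i=\mu\partial_jf^i+((\mu+\lambda)\operatorname{div}f-\kappa p)\delta_{ij}$. Applying $\partial_t+\operatorname{div}(u\,\cdot)$ gives

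$$
\rho D_t\dot f=\partial_j\big(\dot S_j+S_j\operatorname{div}u-S_k\partial_ku^j\big)=-L\dot f+\operatorname{div}\mathcal G,
$$

with $|\mathcal G|\lesssim|\nabla u|(|\nabla f|+\kappa)$. Testing with $\dot f$ proves (3.4).

Define

$$
\omega(T)^2=\int\min(|\xi|,T^{1/2}|\xi|^2)\,|\hat u_0(\xi)|^2d\xi .
$$

For $u_0\in H^{1/2}$ we have $\omega(T)\le\|u_0\|_{H^{1/2}}$, and $\omega(T)\to0$ as $T\to0$.

**Proposition 3.1.** Let a smooth solution on $[0,T]$, $T\le1$, satisfy $\rho\le R$, $\|\rho_0-1\|_2\le M$ and $N_T(u)\le1$. Put

$$
\Pi=\sup_{t\le T}(\|p\|_2+\|p\|_6)+\|\nabla u\|_{L^2(0,T;L^2)} .
$$

Then, with $C=C(R,M)$,

$$
\Pi\le C,\qquad N_T(u)\le C\big(\omega(T)+T^{1/4}\Pi\big).
$$

*Proof.* By (2.6) and (2.11), $\Pi\le C$ and $\int_0^T\theta\le C$. Any solution of (3.1) satisfies $\|\nabla f\|_6\lesssim e_2^{1/2}+\kappa\Pi$. Therefore

$$
\int|\nabla u||\nabla f|^2\lesssim(\theta e_1)^{1/2}(e_2^{1/2}+\kappa\Pi),\qquad
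\int|\nabla u|^2|\nabla f|^2\lesssim\theta(e_2+\kappa\Pi^2). \tag{3.5}
$$

*The pressureless part.* For $\kappa=0$ we obtain

$$
e_0'+2e_1=0,\qquad e_1'+e_2\le C\theta e_1,\qquad e_2'+e_3\le C\theta e_2 .
$$

For $\tau\le T$ set

$$
J_f(\tau)=\sup_{t\le\tau}(te_1+t^2e_2)+\int_0^\tau(e_1+te_2+t^2e_3)\,dt .
$$

Gronwall's lemma, applied successively with weights $1,t,t^2$, gives $J_f(\tau)\lesssim\|f(0)\|_2^2$. Applied to the last two inequalities with weights $1,t$, it gives $J_f(\tau)\lesssim\tau\|\nabla f(0)\|_2^2$.

Now let $f(0)=u_0$, and split $u_0$ at frequency $\tau^{-1/2}$. The equation is linear and $J_f^{1/2}$ is a seminorm in $f$, so

$$
J_f(\tau)\lesssim\int\min(1,\tau|\xi|^2)|\hat u_0|^2d\xi .
$$

The right side is equivalent to the squared $K$-functional of the couple $(L^2,\dot H^1)$. Fubini's theorem now gives

$$
N_T(f)^2\lesssim\sup_{\tau\le T}\tau^{-1/2}J_f(\tau)+\int_0^T\tau^{-3/2}J_f(\tau)\,d\tau\lesssim\omega(T)^2 .
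$$

*The pressure part.* The field $u-f$ solves (3.1) with $\kappa=1$ and zero data. For this field, (3.3), (3.5) and Gronwall's lemma give $\sup e_1+\int_0^Te_2\lesssim\Pi^2$. Multiplying (3.4) by $t$ then gives $\sup te_2+\int_0^Tte_3\lesssim\Pi^2$. Hence $N_T(u-f)\lesssim T^{1/4}\Pi$. ∎

### 3.2. The density

**Proposition 3.2.** Consider a Fujita–Kato solution on $[0,T]$, $T\le1$. Put $\psi=\Psi(\rho u)$, $N=N_T(u)$ and $\delta=T^{1/4}+N+N^2$. For almost every $t$,

$$
\Big|\nu\log\frac{\eta(t)}{\eta(0)}+\psi(t,X(t))-\psi_0(X(0))\Big|\le C\delta\quad m\text{-a.e.}, \tag{3.6}
$$

$$
\|\psi(t)-e^{t\Delta}\psi_0\|_\infty\le C\delta. \tag{3.7}
$$

*Proof.* Applying $\Psi$ to the momentum equation gives

$$
\partial_t\psi=F-\mathcal R_{jk}(\rho u^ju^k),\qquad 
\dot\psi-\nu\operatorname{div}u=-p+[u^j,\mathcal R_{jk}](\rho u^k). \tag{3.8}
$$

Since $\partial_t\psi\in L^1_tL^2$ and $\nabla\psi\in L^\infty_tL^2$, the chain rule holds for $\psi$ along trajectories, by mollification as in Lemma 2.1.

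The commutator at a point $x$ is bounded by

$$
C\int\frac{|u(x)-u(x')|}{|x-x'|^3}|u(x')|\,dx'
\lesssim\|u\|_\infty\big(r^{1/2}\|\nabla u\|_6+r^{-1/2}\|u\|_6\big).
$$

Here we used Morrey's inequality for $|x-x'|<r$ and Hölder's inequality elsewhere. Optimizing in $r$ bounds this by $C\theta$. Now (2.11) and (2.12) give (3.6).

For (3.7), write

$$
\psi(t)-e^{t\Delta}\psi_0=(1-e^{t\Delta})\psi(t)+e^{t\Delta}\int_0^t\partial_s\psi\,ds .
$$

By (2.3) and (3.8), its $L^\infty$ norm is at most a constant times

$$
t^{1/4}\|\nabla u(t)\|_2+t^{-3/4}\int_0^t\|F\|_2\,ds+t^{-1/2}\int_0^t\|u\|_6^2\,ds\lesssim\delta. \qquad∎
$$

**Proof of Theorem B(2).** Fix $t>0$ for which (3.6) and (3.7) hold. Since $e^{t\Delta}\psi_0$ is bounded, $\eta(t)$ is comparable to $(\rho_0e^{\psi_0/\nu})(X(0))$ for $m$-almost every curve. Both assertions follow, because $X(0)_\#m=\rho_0\,dx$. ∎

### 3.3. Continuation

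**Lemma 3.3.** A smooth solution on $[0,T^*)$, $T^*<\infty$, continues past $T^*$ if $\rho$ is bounded and $N_{T^*}(u)<\infty$.

*Proof.* Work on $[T^*/2,T^*)$. By (2.6) and (2.10), $F$ and $\nabla w$ lie in $L^2_t(H^1\cap W^{1,6})$. Hence $\operatorname{div}u\in L^2_tL^\infty$, and $1/\rho$ is bounded.

Differentiating the continuity equation gives, for $q=2,6$,

$$
\frac d{dt}\|\nabla\rho\|_q\lesssim(1+\|\nabla u\|_\infty)\|\nabla\rho\|_q+\|\nabla F\|_q .
$$

The logarithmic estimate for $\nabla^2\mathcal B$ gives

$$
\|\nabla u\|_\infty\le\|\nabla w\|_\infty+C\log(e+\|\nabla\rho\|_6).
$$

Thus $\nabla\rho\in L^\infty_t(L^2\cap L^6)$, $\nabla u\in L^1_tL^\infty$ and $\nabla^2u\in L^2_tL^3$.

Divide the momentum equation by $\rho$. For integers $k\ge3$, the usual $H^k$ energy estimate, with the Moser and Kato–Ponce inequalities, gives

$$
\frac d{dt}\|(\rho-1,u)\|_{H^k}^2\le C_k\big(1+\|\nabla u\|_\infty+\|\nabla\rho\|_6^4+\|\nabla^2u\|_3^2\big)\|(\rho-1,u)\|_{H^k}^2 .
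$$

Here $C_k$ also depends on $\sup1/\rho$. The coefficient is integrable, so all Sobolev norms stay bounded. ∎

## 4. Existence: Theorems B(1) and C

### Step 1. A uniform lifespan for smooth data

Let $M\ge1$ bound $\|\rho_0\|_\infty$, $\|\rho_0-1\|_2$ and $\|\psi_0\|_\infty$. Put $R=4Me^{2M/\nu}$. Suppose that $T\le1$ and $\omega(T)+T^{1/4}\le\varepsilon_0$, where $\varepsilon_0=\varepsilon_0(M)$ is small.

On any $[0,t]\subset[0,T]$ where $\rho\le R$ and $N_t(u)\le1$, Propositions 3.1 and 3.2 give

$$
N_t(u)\le C\varepsilon_0\le\tfrac12,\qquad 
\Big|\log\frac{\eta(t)}{\eta(0)}\Big|\le\frac{2M}\nu+C\varepsilon_0\le\frac{2M}{\nu}+\log2. \tag{4.1}
$$

In particular $\rho\le R/2$. By continuity and Lemma 3.3, the solution exists on $[0,T]$ and satisfies (4.1) there.

### Step 2. Global bounds for small smooth data

Assume the hypotheses of Theorem C. Set $T_0=(\varepsilon_0/2)^4$ and take $\varepsilon\le\varepsilon_0/2$, so that Step 1 applies on $[0,T_0]$. We work on a time interval where $\rho\le2R$. Define

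$$
G(s)=s\int_1^s\frac{P(r)}{r^2}dr,\qquad G_3(s)=s\int_1^s\frac{P(r)^3}{r^2}dr .
$$

On $(0,2R]$ we have $0\le G_3\lesssim G\lesssim(s-1)^2$. Also $P^2\lesssim G$, because

$$
P(s)^2/s=\int_1^s(2rP'-P)P\,r^{-2}dr .
$$

Adding (3.2) for $f=u$ to the integral of (2.5) for $G$ therefore gives

$$
\sup_t\|p\|_2^2+\int\|\nabla u\|_2^2\,dt\lesssim\varepsilon^2. \tag{4.2}
$$

Thus $\Pi\lesssim\varepsilon^{1/3}$, and Proposition 3.1 gives $N_{T_0}(u)\lesssim\varepsilon^{1/3}$.

From now on take $f=u$ in the $e_j$, and set

$$
Y(t)=\sup_{[T_0,t]}(e_1+e_2)+\int_{T_0}^t(e_2+e_3).
$$

The constants below depend only on $M,\mu,\lambda,P$. By (3.3), (3.4), (4.2) and $\|\nabla u\|_3^3\le\|\nabla u\|_2^2+\|\nabla u\|_4^4$,

$$
Y(t)\lesssim\varepsilon^{2/3}+\int_{T_0}^t\|\nabla u\|_4^4 .
$$

Put $\Omega=\operatorname{curl}u$. Since $\rho\dot u=\nabla F-\mu\operatorname{curl}\Omega$, we have $\|\nabla(F,\Omega)\|_q\lesssim\|\rho\dot u\|_q$ for $q=2,6$. As long as $Y\le1$, it follows that

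$$
\int_{T_0}^t\|(F,\Omega)\|_4^4\lesssim\int_{T_0}^t\|(F,\Omega)\|_2\,e_2^{3/2}\lesssim Y^{3/2}.
$$

Equation (2.5) for $G_3$ gives

$$
\nu\frac d{dt}\int G_3(\rho)+\int p^4=-\int p^3F .
$$

Hence $\int_{T_0}^t\|p\|_4^4\lesssim\varepsilon^2+Y^{3/2}$. Since $\|\nabla u\|_4\lesssim\|(F,\Omega,p)\|_4$, we conclude that $Y\lesssim\varepsilon^{2/3}+Y^{3/2}$. For small $\varepsilon$, continuity yields $Y\lesssim\varepsilon^{2/3}$.

Let $c=\min_{[R,2R]}P>0$. Along a trajectory, whenever $\rho\ge R$,

$$
\nu D_t\log\rho=-p-F\le F^2/(4c).
$$

Also $\|F\|_\infty^2\lesssim e_2+e_3$. Integrating from the last time at which $\rho=R$ gives $\rho\le Re^{CY}\le3R/2$. This closes the assumption $\rho\le2R$. By Lemma 3.3 the solution is global, and $N_T(u)\le C(M,T)$ for every $T$.

### Step 3. Approximation of the data

The approximation must preserve the bound on $\psi_0$. Take $\tau=\tau_n\to0$ and $u_0^n=e^{\tau\Delta}u_0$. Write

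$$
\Psi(\rho_0u_0^n)=e^{\tau\Delta}\psi_0+e^{\tau\Delta}\Psi(\rho_0(u_0^n-u_0))+(1-e^{\tau\Delta})\Psi(\rho_0u_0^n).
$$

By (2.3), the last two terms are bounded in $L^\infty$ by

$$
C\big(\tau^{-1/4}\|u_0^n-u_0\|_2+\tau^{1/4}\|\nabla u_0^n\|_2\big).
$$

This tends to zero by dominated convergence in Fourier space, since $u_0\in H^{1/2}$.

Next put $\rho_0^n=e^{\sigma_n\Delta}\rho_0$, with $\sigma_n\to0$ so fast that $(\rho_0^n-\rho_0)u_0^n\to0$ in $L^2\cap L^6$. These data are smooth and $\inf\rho_0^n>0$. By (2.3),

$$
\limsup\|\Psi(\rho_0^nu_0^n)\|_\infty\le\|\psi_0\|_\infty .
$$

The other relevant norms, including $\omega$, do not increase, and any lower bound for $\rho_0$ is preserved. After replacing $M$ by $M+1$, Step 1 gives solutions $(\rho^n,u^n)$ on a common interval $[0,T]$, with $\rho^n$ and $N_T(u^n)$ uniformly bounded. In the setting of Theorem C, Step 2 allows every $T$.

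### Step 4. Compactness

By (2.6) and (3.2), $\rho^n-1$ and $\sqrt{\rho^n}u^n$ are bounded in $L^\infty_tL^2$. By (2.4) and (2.10), $\|u^n(t)\|_{H^1}\le Ct^{-1/4}$, and $\partial_tu^n$ is bounded in $L^2(s,T;L^2)$ for each $s>0$. Along a subsequence,

$$
u^n\to u\ \text{ in }L^2(0,T;L^2_{\rm loc}),\qquad 
\rho^n\to\rho\ \text{ in }C([0,T];H^{-1}_{\rm loc})\text{ and weakly-}*\text{ in }L^\infty .
$$

The limit solves the continuity equation.

For strong convergence of the density we follow Lions [22]. Bars denote weak limits. The fluxes $F^n$ are bounded in $L^2(s,T;H^1)$, so $\overline{\rho F}=\rho\overline F$.

Let $b(s)=s\log s-s+1$ and $\zeta=\overline{b(\rho)}-b(\rho)$. Since $0\le b\le(s-1)^2$, we have $\zeta\in L^\infty_t(L^1\cap L^\infty)$. Uniform convexity on bounded intervals gives $\zeta\gtrsim\overline{(\rho^n-\rho)^2}$. Equation (2.5) extends to $b$ by approximation, and yields

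$$
\partial_t\zeta+\operatorname{div}(\zeta u)=-\nu^{-1}\,\overline{(\rho^n-\rho)(P(\rho^n)-P(\rho))}\le C\zeta,\qquad\zeta|_{t=0}=0 .
$$

Integration in space and Gronwall's lemma give $\zeta=0$.

So $\rho^n\to\rho$ in $L^2_{\rm loc}$, and the limit solves (1.1) with the given data. Moreover $\dot u^n\rightharpoonup\dot u$ in $L^2(s,T;H^1)$, so $N_T(u)<\infty$ by lower semicontinuity. The density bounds pass to the limit, including the lower bound from (4.1).

Finally, (3.2) for the approximations implies $\int\rho|u|^2(s)\le\int\rho_0|u_0|^2+Cs$ for almost every $s$. Combine this with the energy equality on $[s,t]$ from §2.2 and let $s\to0$ to get (1.3). This proves Theorem B(1). A diagonal argument in $T$ proves Theorem C. ∎

## 5. Uniqueness: Theorem A

Let $(\rho_1,u_1)$ be a weak solution and $(\rho_2,u_2)$ a Fujita–Kato solution with the same data. Constants may now depend on the norms of both solutions. Until the last step we work with $t\le\min(1,T)$. A dot on a quantity with index $i$ refers to the velocity $u_i$.

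Write $\delta\beta=\beta(\rho_1)-\beta(\rho_2)$ for any function $\beta$, and set

$$
z=w_1-w_2,\qquad y=v_1-v_2,\qquad E=\|\sqrt{\rho_1}z\|_2,\qquad V=\|z\|_{H^1}.
$$

Thus $u_1-u_2=z+y$ and $E\lesssim V$. The function

$$
K(t)=t^{-1/4}(1+\|u_2\|_{H^1})+t^{1/4}\|\sqrt{\rho_2}\dot u_2\|_2+t^{3/4}\|\nabla\dot u_2\|_2
$$

is at least $1$ and is square integrable in time. By (2.10) and interpolation,

$$
\begin{gathered}
\|\nabla w_2\|_2\lesssim t^{1/4}K,\qquad \|\nabla^2w_2\|_2+\|F_2\|_{H^1}\lesssim t^{-1/4}K,\\
\|\nabla^2w_2\|_6+\|\nabla F_2\|_6\lesssim t^{-3/4}K,\qquad
\|\nabla w_2\|_3\lesssim K,\qquad\|\nabla w_2\|_\infty\lesssim t^{-1/2}K .
\end{gathered} \tag{5.1}
$$

### Step 1. Displacement and compression

Disintegrate the measures of Lemma 2.1 over the initial point, $m_i=\int m_{i,x}\,\rho_0(x)\,dx$, and set

$$
m=\int m_{1,x}\otimes m_{2,x}\,\rho_0(x)\,dx .
$$

This is a measure on pairs of trajectories with $X_1(0)=X_2(0)$ and $X_i(t)_\#m=\rho_i(t)\,dx$. In particular $\|f(X_i)\|_{L^q(m)}\lesssim\|f\|_q$. Define

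$$
A(t)=\|X_1-X_2\|_{L^2(m)}+\|X_1-X_2\|_{L^3(m)},\qquad 
\Lambda(t)=\|\log(\eta_1/\eta_2)\|_{L^2(m)},
$$

$$
W(t)=\sup_{0<s\le t}\big(s^{-3/4}A(s)+s^{-1/2}\Lambda(s)\big).
$$

The quantity $W$ is finite. Indeed, the energy bounds put $u_i(X_i)$ in $L^\infty_tL^2(m)\cap L^2_tL^6(m)$, hence in $L^4_tL^3(m)$. They also put $\operatorname{div}u_i(X_i)$ in $L^2_tL^2(m)$. Note that $A+\Lambda\le W$.

**Lemma 5.1.** Let $\beta$ be Lipschitz on bounded intervals, let $r\in\{3/2,2\}$, and let $\varphi\in L^2$ with $\nabla\varphi\in L^r$. Then

$$
\Big|\int\delta\beta\,\varphi\Big|\le C_\beta\big(A\|\nabla\varphi\|_r+\Lambda\|\varphi\|_2\big).
$$

For $\beta(s)=s$ the second term may be omitted.

*Proof.* By density take $\varphi\in C_c^\infty$. Subtract a constant so that $\beta(0)=0$. On the range of the densities, $Q(s)=\beta(s)/s$ and $sQ'(s)$ are bounded. Thus $|Q(\eta_1)-Q(\eta_2)|\lesssim|\log(\eta_1/\eta_2)|$. Now

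$$
\int\delta\beta\,\varphi=\int Q(\eta_2)\big(\varphi(X_1)-\varphi(X_2)\big)dm+\int\big(Q(\eta_1)-Q(\eta_2)\big)\varphi(X_1)\,dm .
$$

Apply (2.2), Hölder's inequality and the maximal theorem. ∎

In particular $\|\delta P\|_{H^{-1}}\lesssim W$. We may also test with $\varphi=\mathcal B\operatorname{div}g\in W^{1,3/2}\subset L^2$, for $g\in L^{3/2}$. Together with (2.7), these two bounds give

$$
\|y\|_2+\|y\|_3\lesssim W,\qquad\|F_1-F_2\|_2\lesssim V+W. \tag{5.2}
$$

We shall apply the lemma to products, using

$$
\|\nabla(fg)\|_{3/2}\lesssim\|\nabla f\|_2\|\nabla g\|_2,\qquad\|fg\|_2\lesssim\|f\|_{H^1}\|g\|_{H^1}. \tag{5.3}
$$

### Step 2. The relative energy inequality

The field $U=u_2+y=w_2+v_1$ is admissible on $[s,t]$ for $s>0$, and $u_1-U=z$. Adding (1.3) and (2.9) for the first solution gives, for almost every $t$,

$$
\tfrac12E(t)^2\le r(s)-\int_s^t\Big(\int\rho_1z\cdot(\partial_t+u_1\cdot\nabla)U+\langle Lu_1+\nabla p_1,z\rangle\Big), \tag{5.4}
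$$

where

$$
r(s)=\tfrac12\int\rho_0|u_0|^2+\int\rho_1\big(\tfrac12|U|^2-u_1\cdot U\big)(s)+\int_0^s\!\!\int p_1\operatorname{div}u_1 .
$$

We claim that $\limsup_{s\to0}r(s)\le0$. Test both continuity equations on $[0,s]$ with the time-independent function $|u_2(s)|^2$. Since $\rho_iu_i\in L^4_tL^3$,

$$
\Big|\int(\rho_1-\rho_2)|u_2|^2(s)\Big|\lesssim s^{3/4}\|\nabla u_2(s)\|_2^2\lesssim s^{1/4}.
$$

In particular $\sqrt{\rho_1}u_2$ is bounded in $L^2$, so $E$ is bounded.

Next test both momentum equations with $u_2(s)$. Since $\|\rho_iu_i\otimes u_i\|_2\lesssim\|\nabla u_i\|_2^{3/2}$,

$$
\Big|\int(\rho_1u_1-\rho_2u_2)\cdot u_2(s)\Big|\lesssim s^{-1/4}\sum_i\int_0^s\big(1+\|\nabla u_i\|_2^{3/2}\big)
\lesssim s^{3/4}+\sum_i\Big(\int_0^s\|\nabla u_i\|_2^2\Big)^{3/4}.
$$

This tends to zero. Also $y(s)\to0$ in $L^2$. Hence

$$
r(s)=\tfrac12\int\rho_0|u_0|^2-\tfrac12\int\rho_2|u_2|^2(s)+o(1).
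$$

The claim follows from

$$
\liminf_{s\to0}\int\rho_2|u_2|^2(s)\ge\lim_{s\to0}\int\big(2\rho_2u_2\cdot u_0-\rho_2|u_0|^2\big)(s)=\int\rho_0|u_0|^2. \tag{5.5}
$$

By (2.7) and the equation for $u_2$,

$$
Lu_1+\nabla p_1=Lz-\nu y-\rho_2\dot u_2,
$$

$$
(\partial_t+u_1\cdot\nabla)U=\dot u_2+(z+y)\cdot\nabla w_2+\dot v_1-\dot v_2 .
$$

Insert these identities in (5.4) and let $s\to0$. With $g=\rho_1z$, we obtain

$$
\tfrac12E(t)^2+\int_0^ta(z,z)\le\int_0^t\big(|I_1|+|I_2|+|I_3|+|I_4|\big), \tag{5.6}
$$

where

$$
\begin{aligned}
I_1&=\int(\rho_1-\rho_2)\dot u_2\cdot z,& I_2&=\int g\cdot\big((z+y)\cdot\nabla w_2\big),\\
I_3&=\nu\int y\cdot z,& I_4&=\int g\cdot(\dot v_1-\dot v_2).
\end{aligned}
$$

### Step 3. The four remainders

We show that

$$
|I_1|+|I_2|+|I_3|+|I_4|\lesssim K(E+W)V. \tag{5.7}
$$

Note that $\|g\|_2\lesssim E$ and $\|g\|_6\lesssim V$. Lemma 5.1 and (5.1)–(5.3) give

$$
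\begin{aligned}
|I_1|&\lesssim A\|\nabla\dot u_2\|_2V\le KWV,\\
|I_2|&\lesssim\|\nabla w_2\|_3\big(\|g\|_2\|z\|_6+\|g\|_6\|y\|_2\big)\lesssim K(E+W)V,\\
|I_3|&\lesssim WV .
\end{aligned}
$$

For $I_4$, use (2.8) and $\nu\operatorname{div}u_i=p_i+F_i$ to write

$$
\begin{aligned}
-\nu(\dot v_1-\dot v_2)={}&[z^j+y^j,\mathcal T_j]p_1+[u_2^j,\mathcal T_j]\delta P\\
&+\nu^{-1}\nabla\mathcal B\big(\delta(hP)+h(\rho_1)(F_1-F_2)+F_2\,\delta h\big).
\end{aligned}
$$

*First term.* Its $L^2$ norm is at most $C\|z+y\|_3\|p_1\|_6\lesssim V+W$. Its contribution is at most $CE(V+W)$.

*Second term.* Up to sign, its pairing with $g$ is $\int\delta P\,\varphi$, where $\varphi=[u_2^j,\partial_j\partial_k\mathcal B]g^k$. We have

$$
\|\varphi\|_2+\|\nabla\varphi\|_{3/2}\lesssim\|u_2\|_{H^1}\|g\|_6 .
$$

The $L^2$ bound is Hölder's inequality. For the gradient, write $\partial_j\partial_k\mathcal B=-\mathcal R_{jk}+\mathcal R_{jk}\mathcal B$. The first part is covered by (2.1). For the second, Hölder's inequality suffices, since $\mathcal R_{jk}\mathcal B$ and $\nabla\mathcal R_{jk}\mathcal B$ are bounded on $L^q$ for $1<q<\infty$. Lemma 5.1 now bounds the contribution by $CKWV$.

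*Third term.* Put $\phi=\mathcal B\operatorname{div}g$, so that $\|\phi\|_{H^1}\lesssim E$. Lemma 5.1, (5.2) and (5.3) give

$$
\Big|\int\delta(hP)\phi\Big|\lesssim WE,\qquad
\Big|\int h(\rho_1)(F_1-F_2)\phi\Big|\lesssim(V+W)E,
$$

$$
\Big|\int\delta h\,F_2\phi\Big|\lesssim(A+\Lambda)\|F_2\|_{H^1}E\lesssim t^{1/2}W\,t^{-1/4}KE\le KWE .
$$

Since $E\lesssim V$ and $K\ge1$, this proves (5.7).

Fix a small $\tau>0$ and put

$$
\epsilon=\|K\|_{L^2(0,\tau)},\qquad Z(t)=\|E\|_{L^\infty(0,t)}+\|V\|_{L^2(0,t)}<\infty .
$$

By (2.4), (5.6) and (5.7), $Z^2\le C\epsilon(Z+W)Z$ on $[0,\tau]$, with $C$ independent of $\tau$. For $\tau$ small enough,

$$
Z(t)\le C\epsilon W(t)\qquad(t\le\tau). \tag{5.8}
$$

### Step 4. Closing the trajectory estimates

By (2.12),

$$
-\nu\frac d{dt}\log\frac{\eta_1}{\eta_2}=P(\eta_1)-P(\eta_2)+(F_1-F_2)(X_1)+F_2(X_1)-F_2(X_2).
$$

By (2.2), (5.1) and (5.2), the $L^2(m)$ norm of the right side is at most

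$$
C\big(\Lambda+V+W+A\|\nabla F_2\|_6\big)\lesssim V+KW .
$$

Here we used the $L^3$ part of $A$. Integrating in time,

$$
t^{-1/2}\Lambda(t)\lesssim Z(t)+\epsilon W(t). \tag{5.9}
$$

For the displacement, write

$$
(X_1-X_2)'=z(X_1)+y(X_1)+\big(w_2(X_1)-w_2(X_2)\big)+\big(v_2(X_1)-v_2(X_2)\big).
$$

In $L^2(m)\cap L^3(m)$, the first three terms are bounded by constants times

$$
E^{1/2}V^{1/2},\qquad W,\qquad \|\nabla w_2\|_\infty A\lesssim t^{1/4}KW .
$$

For the last term let $\ell\ge1$. Use the log-Lipschitz bound where $|X_1-X_2|\ge e^{-\ell}$, and (2.2) elsewhere. This gives

$$
|v_2(X_1)-v_2(X_2)|\lesssim\ell|X_1-X_2|+e^{-\ell}\big(\mathsf M\nabla v_2(X_1)+\mathsf M\nabla v_2(X_2)\big).
$$

Its norm is therefore at most $C(\ell A+e^{-\ell})$. Integrating in time, and using $1\le t^{1/4}K$ for the second term, we obtain

$$
t^{-3/4}A(t)\lesssim Z(t)+\epsilon W(t)+\ell\int_0^tW+e^{-\ell}. \tag{5.10}
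$$

The right sides of (5.9) and (5.10) are nondecreasing in $t$. Take suprema, use (5.8), and reduce $\tau$ to absorb $C\epsilon W$. Then

$$
W(t)\le C\ell\int_0^tW+Ce^{-\ell}\qquad(t\le\tau),
$$

with $C$ and $\tau$ independent of $\ell$. Gronwall's lemma gives $W(t)\le Ce^{-\ell(1-Ct)}$.

As in Yudovich's argument [25], let $\ell\to\infty$. Then $W=0$ on an initial interval. On that interval $\rho_1=\rho_2$, so $y=0$, and (5.8) gives $z=0$. Hence $u_1=u_2$ there.

### Step 5. The whole interval

Let $t_0>0$ be the supremum of the times up to which the solutions agree, and suppose $t_0<T$. By continuity, their densities and momenta agree at $t_0$. The energy equality for the second solution on $[s,t_0]$, together with (5.5), gives

$$
\tfrac12\int\rho_2|u_2|^2(t_0)+\int_0^{t_0}a(u_2,u_2)\ge\tfrac12\int\rho_0|u_0|^2+\int_0^{t_0}\!\!\int p_2\operatorname{div}u_2 .
$$

Subtracting this from (1.3) shows that the first solution satisfies the energy inequality starting at $t_0$, with data $(\rho_2(t_0),u_2(t_0))$. The second solution, restarted at $t_0$, is again a Fujita–Kato solution. Steps 1–4 give equality beyond $t_0$, a contradiction. This proves Theorem A. ∎

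## References

1. L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, Birkhäuser, 2005, §8.2.
2. A. P. Calderón, Commutators of singular integral operators, *Proc. Nat. Acad. Sci. USA* 53 (1965).
3. R. Coifman, Y. Meyer, On commutators of singular integrals and bilinear singular integrals, *Trans. Amer. Math. Soc.* 212 (1975).
4. G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna–Lions flow, *J. Reine Angew. Math.* 616 (2008).
5. R. Danchin, Global existence in critical spaces for compressible Navier–Stokes equations, *Invent. Math.* 141 (2000).
6. R. Danchin, Well-posedness in critical spaces for barotropic viscous fluids with truly not constant density, *Comm. PDE* 32 (2007).
7. R. Danchin, Global well-posedness for two-dimensional inhomogeneous viscous flows with rough data via dynamic interpolation, *Anal. PDE* 18 (2025). See also R. Danchin, S. Wang, arXiv:2201.11011.
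8. R. Danchin, F. Fanelli, M. Paicu, A well-posedness result for viscous compressible fluids with only bounded density, *Anal. PDE* 13 (2020).
9. R. Danchin, P. B. Mucha, Compressible Navier–Stokes equations with ripped density, *Comm. Pure Appl. Math.* 76 (2023).
10. R. Danchin, P. B. Mucha, P. Tolksdorf, Lorentz spaces in action on pressureless systems arising from models of collective behavior, *J. Evol. Equ.* 21 (2021).
11. B. Desjardins, Regularity of weak solutions of the compressible isentropic Navier–Stokes equations, *Comm. PDE* 22 (1997).
12. R. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).
13. E. Feireisl, B. J. Jin, A. Novotný, Relative entropies, suitable weak solutions, and weak–strong uniqueness for the compressible Navier–Stokes system, *J. Math. Fluid Mech.* 14 (2012).
14. P. Germain, Weak–strong uniqueness for the isentropic compressible Navier–Stokes system, *J. Math. Fluid Mech.* 13 (2011).
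15. T. Hao, F. Shao, D. Wei, Z. Zhang, Global well-posedness of inhomogeneous Navier–Stokes equations with bounded density, arXiv:2406.19907.
16. B. Haspot, Existence of global strong solutions in critical spaces for barotropic viscous fluids, *Arch. Ration. Mech. Anal.* 202 (2011).
17. D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).
18. D. Hoff, Dynamics of singularity surfaces for compressible, viscous flows in two space dimensions, *Comm. Pure Appl. Math.* 55 (2002).
19. D. Hoff, Uniqueness of weak solutions of the Navier–Stokes equations of multidimensional, compressible flow, *SIAM J. Math. Anal.* 37 (2006).
20. X. Huang, J. Li, Z. Xin, Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier–Stokes equations, *Comm. Pure Appl. Math.* 65 (2012).
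21. X. Liao, S. M. Zodji, Global-in-time well-posedness of the compressible Navier–Stokes equations with striated density (2025).
22. P.-L. Lions, *Mathematical Topics in Fluid Mechanics*, Vols. 1–2, Oxford University Press, 1996, 1998.
23. J. Nash, Le problème de Cauchy pour les équations différentielles d'un fluide général, *Bull. Soc. Math. France* 90 (1962).
24. L. Pescatore, A. Violini, Uniqueness of solutions to the 2D compressible Navier–Stokes equations for bounded densities, arXiv:2610.18178.
25. V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, *Zh. Vychisl. Mat. Mat. Fiz.* 3 (1963).
26. X. Wang, J. Wu, F. Xu, Fujita–Kato solution for the 3D compressible pressureless Navier–Stokes equations with discontinuous and large-variation density, arXiv:2508.09764.
27. P. Zhang, Global Fujita–Kato solution of 3-D inhomogeneous incompressible Navier–Stokes system, *Adv. Math.* 363 (2020).
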